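\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{rem}[defn]{Remark}
\newtheorem*{prob}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Simultaneous renorming]{On the simultaneous renorming of super-reflexive and UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p\le 2\le q<\infty$, and let $X$ be a Banach space of martingale type $p$ and martingale cotype $q$. We show that $X$ has a single equivalent norm which is both $p$-uniformly smooth and $q$-uniformly convex. This solves a problem of Pisier. More generally, any modulus of convexity and any modulus of smoothness attained by two renormings of $X$ are attained together, up to constants. The new norm can be taken arbitrarily close to the given one and invariant under its isometries. The proof rests on a substitute for convolution in infinite dimension, which smooths a function while keeping its sub-mean value inequalities. The same method shows that every UMD space has Burkholder functions with H\"older continuous derivative, of optimal order, and with constants arbitrarily close to the UMD constants.
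\end{abstract}
\maketitle

\section{Introduction}

The moduli of convexity and of smoothness of a Banach space $X$ are
\begin{align*}
\delta(t)&=\inf\big\{1-\tfrac12\|x+y\| : \|x\|=\|y\|=1,\ \|x-y\|\ge t\big\},\\
\rho(t)&=\sup\big\{\tfrac12(\|x+h\|+\|x-h\|)-1 : \|x\|=1,\ \|h\|\le t\big\}.
\end{align*}
The norm is \emph{$q$-uniformly convex} if $\delta(t)\ge ct^q$ for some $c>0$, and \emph{$p$-uniformly smooth} if $\rho(t)\le Ct^p$ for some $C$. Throughout, $1<p\le2\le q<\infty$. Let $T_p(X)$ and $K_q(X)$ be the least constants such that
\begin{align*}
\E\Big\|\sum_k d_k\Big\|^p&\le T_p(X)^p\sum_k\E\|d_k\|^p,\\
\sum_k\E\|d_k\|^q&\le K_q(X)^q\,\E\Big\|x+\sum_kd_k\Big\|^q
\end{align*}
for all $x\in X$ and all finite dyadic martingale difference sequences $d_k=\eps_kv_k(\eps_1,\dots,\eps_{k-1})$, where the $\eps_k$ are independent random signs. When these constants are finite, $X$ is said to have \emph{martingale type $p$} and \emph{martingale cotype $q$} respectively. Enflo \cite{Enflo} proved that super-reflexive spaces have equivalent uniformly convex norms. Pisier \cite{Pisier75} proved that $T_p(X)<\infty$ exactly when $X$ has an equivalent $p$-uniformly smooth norm, that $K_q(X)<\infty$ exactly when it has an equivalent $q$-uniformly convex norm, and that each super-reflexive space satisfies these conditions for some $p$ and $q$.

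For $1<s<\infty$, let $C_s(X)$ be the supremum of the norms on $L_s(X)$ of all martingale transforms by signs. The space is UMD if $C_s(X)<\infty$. In a UMD space, martingale type and cotype coincide with Rademacher type and cotype, and the type is non-trivial; see \cite{HNVW,PisierBook}. The class of super-reflexive spaces is strictly larger, even among lattices, by Bourgain's examples \cite{Bourgain} and by the iterated $L_p(L_q)$ spaces of Qiu \cite{Qiu}. For the properties lying in between, see \cite{Neerven}.

Pisier's theorem produces two different norms, and he asked whether one norm can do both jobs (see \cite[Chapter 10]{PisierBook}). This is so when $p=q=2$, by Kwapie\'n's theorem, and for $p$-convex and $q$-concave lattices (see \cite{Figiel} and \cite[\S1.f]{LT}). In general, Asplund's averaging \cite{Asplund,DGZ} and complex interpolation give a norm which is both uniformly convex and uniformly smooth, but they do not keep the exponents. To our knowledge the question has remained open, also for UMD spaces.

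Our main result, Theorem \ref{main}, answers it positively, for arbitrary moduli. \emph{If one equivalent norm on $X$ has modulus of convexity $\delta_1$ and another has modulus of smoothness $\rho_2$, then the norm of $X$ can be approximated by norms whose moduli satisfy both}
$$\delta(t)\ge c\,\delta_1(ct)\quad\text{and}\quad\rho(t)\le C\rho_2(Ct).$$
For power types, the dependence on $T_p(X)$ and $K_q(X)$ is optimal. In particular, a UMD space has an equivalent norm which is $p$-uniformly smooth and $q$-uniformly convex if and only if it has type $p$ and cotype $q$. We also characterize the UMD spaces of type $p$ by the smoothness of their Burkholder functions (Theorem \ref{burk}).

Both results come from a smoothing theorem (Theorems \ref{smooth} and \ref{homog}). We regard the required properties of the smoothed function as a system of linear inequalities. If the system had no solution, duality would give a Markov chain whose displacement has three parts: one prescribed by the convexity conditions, a forward martingale and a backward martingale. The two martingales are controlled through their large oscillations, which do not depend on the direction of time. The joint use of forward and backward martingales goes back to the crossing estimate of Lyons and Zheng \cite{LZ}, and was brought to uniformly smooth spaces by Naor, Peres, Schramm and Sheffield \cite{NPSS}. The stopping argument of Lemma \ref{jump} is the one familiar from variation inequalities \cite{PX}.

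\section{Some elementary estimates}

All spaces are regarded as real and have dimension at least $2$. We write $B$ for the closed unit ball of $X$, and
$$\Delta_hF(x)=\tfrac12\big(F(x+h)+F(x-h)\big)-F(x).$$
We shall use that $\rho$ is convex with $\rho(t)\le t$, and that comparison with Hilbert space gives $\delta(t)\le t^2/4$ and $\rho(t)\ge\sqrt{1+t^2}-1$; see \cite[\S1.e]{LT}.

\begin{defn}
A non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ is an \emph{upper modulus} of $X$ if there is $\phi:X\to[0,\infty)$ such that, for all $x,h\in X$,
$$\phi(0)=0,\qquad\phi(x)\ge\|x\|-1,\qquad\Delta_h\phi(x)\le\omega(\|h\|).$$
A non-decreasing function $\gamma:[0,2]\to[0,\infty)$ is a \emph{lower modulus} of $X$ if there is a convex function $\psi:3B\to[0,1]$, invariant under the group of linear isometries of $X$, such that
$$\Delta_h\psi(x)\ge\gamma(\|h\|)\quad\text{whenever }\tfrac12\le\|x\pm h\|\le2.$$
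\end{defn}

Taking $x=0$ shows that an upper modulus satisfies $\omega(t)\ge t-1$. The first lemma is Pisier's construction \cite{Pisier75}.

\begin{lem}\label{power}
If $T=T_p(X)<\infty$, then $(Tt)^p$ is an upper modulus of $X$. If $K=K_q(X)<\infty$, then $(t/3K)^q$ is a lower modulus of $X$.
\end{lem}

\begin{proof}
With $(d_k)$ ranging over finite dyadic martingale difference sequences, put
\begin{align*}
\phi(x)&=\sup\Big\{\E\Big\|x+\sum d_k\Big\|^p-T^p\sum\E\|d_k\|^p\Big\},\\
\psi_0(x)&=\inf\Big\{\E\Big\|x+\sum d_k\Big\|^q-K^{-q}\sum\E\|d_k\|^q\Big\}.
\end{align*}
Multiplying $x+\sum d_k$ by a further random sign shows that $\phi(x)\le T^p\|x\|^p$. Clearly $\phi(x)\ge\|x\|^p\ge\|x\|-1$ and $0\le\psi_0(x)\le\|x\|^q$. Now take a first step $\pm h$, followed by an almost extremal sequence for $x\pm h$. This gives
$$\Delta_h\phi(x)\le T^p\|h\|^p,\qquad\Delta_h\psi_0(x)\ge K^{-q}\|h\|^q.$$
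Being locally bounded and midpoint convex, $\psi_0$ is convex. It is invariant under isometries, so we may take $\psi=3^{-q}\psi_0$.
\end{proof}

\begin{lem}\label{general}
Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be norms on $X$ with
\begin{equation}\label{equiv}
a^{-1}\|x\|\le\|x\|_1\le\|x\|\le\|x\|_2\le a\|x\|.
\end{equation}
Let $\delta_1$ be the modulus of convexity of the first and $\rho_2$ the modulus of smoothness of the second. Then $2\rho_2(2at)$ is an upper modulus of $X$, and $\delta_1(t/2a)/(36a^2)$ is a lower modulus of $X$.
\end{lem}

\begin{proof}
Let $\chi$ be equal to $0$ on $[0,\frac12]$, to $\frac12(r-\frac12)^2$ on $[\frac12,\frac32]$, and to $r-1$ on $[\frac32,\infty)$. Then $\chi(r)\ge r-1$, $0\le\chi'\le1$, and
$$\chi(r+u)\le\chi(r)+\chi'(r)u+\min(u^2/2,|u|).$$
Put $\phi(x)=\chi(\|x\|_2)$, $r=\|x\|_2$ and $b=\|h\|_2$. If $\chi'(r)\ne0$, then $r\ge\frac12$, and convexity gives $r\rho_2(b/r)\le\frac12\rho_2(2b)$. Also $\min(b^2/2,b)\le\sqrt{1+4b^2}-1\le\rho_2(2b)$. Hence $\Delta_h\phi(x)\le2\rho_2(2b)$.

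For the second assertion, let $\frac12\le\|x\pm h\|\le2$. Changing the sign of $h$ if necessary, assume $\alpha=\|x+h\|_1\ge\beta=\|x-h\|_1$. Put $d=2\|h\|_1$ and $m=(\alpha+\beta)/2\ge\|x\|_1$. Then
$$\Delta_h\|\cdot\|_1^2(x)=\tfrac14(\alpha-\beta)^2+\big(m^2-\|x\|_1^2\big).$$
If $\alpha-\beta\ge d/2$, this is at least $d^2/16\ge\delta_1(d/2)$. Otherwise the vectors $\frac\beta\alpha(x+h)$ and $x-h$ have norm $\beta\le2$ and distance at least $d/2$. Thus $\|x\|_1\le m-\beta\delta_1(d/4)$, and the expression is at least $\beta^2\delta_1(d/4)$. In both cases it is at least $\delta_1(\|h\|/2a)/(4a^2)$. This lower bound passes to suprema, so we may take $\psi(x)=\frac19\sup_u\|ux\|_1^2$, with $u$ ranging over the isometry group of $X$.
\end{proof}

An adapted sequence $(d_k)$ is \emph{conditionally symmetric} if $d_k$ and $-d_k$ have the same conditional law given $\F_{k-1}$.

\begin{lem}\label{jump}
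Let $\omega$ be an upper modulus of $X$, and let $(d_k)_{k\ge1}$ be a conditionally symmetric $X$-valued sequence for a filtration of finite $\sigma$-algebras. There are random variables $a_k\ge0$, vanishing where $d_k=0$, such that
$$\Big\|\sum_{j<k\le l}d_k\Big\|\le4+\sum_{j<k\le l}a_k\quad(j<l),\qquad\E\sum_ka_k\le2\,\E\sum_k\omega(\|d_k\|).$$
\end{lem}

\begin{proof}
Put $u_0=0$ and $u_k'=u_{k-1}+d_k$. If $\|u_k'\|\le2$, let $u_k=u_k'$ and $a_k=0$. Otherwise let $u_k=0$ and $a_k=\|u_k'\|$. The first inequality holds because $d_k=u_k-u_{k-1}+(u_k'-u_k)$ and $\|u_k\|\le2$. Since $\phi(u)\ge\|u\|/2$ for $\|u\|>2$, we have $\frac12a_k+\phi(u_k)\le\phi(u_k')$ in both cases. By symmetry,
$$\E\phi(u_k')\le\E\phi(u_{k-1})+\E\,\omega(\|d_k\|).$$
Sum over $k$ and use $\phi\ge0=\phi(0)$.
\end{proof}

We also recall how second differences control the derivative.

\begin{lem}\label{diff}
Suppose that $F:X\to\R$ is bounded on bounded sets and that $|\Delta_hF(x)|\le M\|h\|^p$ for $x,h\in4rB$. Then $F$ is Fr\'echet differentiable on $rB$, and there $\|F'(x)-F'(y)\|\le C_pM\|x-y\|^{p-1}$.
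\end{lem}

\begin{proof}
Let $x\in rB$ and $h\in4rB$. Two consecutive terms of the sequence $2^k(F(x+2^{-k}h)-F(x))$ differ by at most $M2^{(k+1)(1-p)}\|h\|^p$. So the sequence has a limit $A_x(h)$, and
$$|F(x+h)-F(x)-A_x(h)|\le C_pM\|h\|^p.$$
The limit then exists for all $h$, and $A_x(2h)=2A_x(h)$. The hypothesis gives $A_x(h)+A_x(h')=2A_x(\frac{h+h'}2)$. Thus $A_x$ is additive and locally bounded, hence a bounded linear functional. Finally, expand $F(x+h)$ at $x$ and at $y$, and $F(x)$ at $y$, with $\|h\|=\|x-y\|$. This gives $|(A_x-A_y)(h)|\le 6C_pM\|x-y\|^p$.
\end{proof}

\section{Smoothing of Lipschitz functions}

Let $\mathcal P$ be the set of finitely supported probability measures on $X$. For $\mu\in\mathcal P$, put
$$D_\mu F(x)=\int F(x+h)\,d\mu(h)-F(x).$$
Fix a group $G$ of linear isometries of $X$. We are given $G$-invariant real functions $\underline f\le\overline f$ on $X$, a real function $g$ on $X\times\mathcal P$ with $g(ux,u_*\mu)=g(x,\mu)$ for $u\in G$, and a function $c:[0,\infty)^2\to[0,\infty)$. We look for a $G$-invariant function $F$ such that, for all $x,h\in X$ and $\mu\in\mathcal P$,
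\begin{equation}\label{system}
\begin{gathered}
\underline f(x)\le F(x)\le\overline f(x),\qquad D_\mu F(x)\ge g(x,\mu),\\
|\Delta_hF(x)|\le c(\|x\|+\|h\|,\|h\|).
\end{gathered}
\end{equation}
The next lemma describes the only possible obstruction.

\begin{lem}\label{dual}
Suppose that \eqref{system} has no $G$-invariant solution. Then there are a filtration $(\F_k)$, an integrable stopping time $n$, a uniformly bounded adapted path $x_0,\dots,x_n$ in $X$ with steps $h_k=x_k-x_{k-1}$, and a predictable partition $\{1,\dots,n\}=I\cup J$, with the following properties.
\begin{itemize}
\item[(a)] For $k\in I$, the conditional law $\mu_k$ of $h_k$ given $\F_{k-1}$ belongs to $\mathcal P$. For $k\in J$, there is a random variable $\varrho_k\ge\max(\|x_{k-1}\|,\|x_k\|,\|h_k\|)$. Moreover, with all terms integrable,
\begin{equation}\label{violate}
\E\underline f(x_0)+\E\sum_{k\in I}g(x_{k-1},\mu_k)>\E\overline f(x_n)+\E\sum_{k\in J}c(\varrho_k,\|h_k\|).
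\end{equation}
\item[(b)] Let $\omega$ be an upper modulus of $X$, let $R\ge0$ and $\lambda>0$. Put $b_k=h_k$ if $k\in J$ and $\varrho_k>R$, and $b_k=0$ otherwise. Then there are random variables $a_k\ge0$ such that
$$\lambda\Big\|\sum_{j<k\le l}b_k\Big\|\le8+\sum_{j<k\le l}a_k\quad(0\le j<l\le n)$$
and $\E\sum_ka_k\le2\,\E\sum_k\omega(\lambda\|b_k\|)$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: a flow.} The invariant functions between $\underline f$ and $\overline f$ form a product of compact intervals, indexed by the orbits of $G$. By compactness, some finite part of \eqref{system} has no solution. Let $V$ be the finite set of orbits which it involves. Its inequalities are the bounds $F(v)\ge\underline f(v)$ and $-F(v)\ge-\overline f(v)$ for $v\in V$, and finitely many inequalities of the types
\begin{align*}
(0)&\quad D_\mu F(x)\ge g(x,\mu),\\
(\pm)&\quad\pm\Delta_hF(x)\ge-c(\|x\|+\|h\|,\|h\|).
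\end{align*}
By Farkas' lemma, some non-negative combination of these has left side identically zero and right side strictly positive. Let $\sigma(v)$ and $\tau(v)$ be the multipliers of the lower and upper bounds at $v$. Adding the same small number to all of them, we may assume that they are positive. We normalize so that $\sum_v\sigma(v)=1$.

To each of the other inequalities, with multiplier $\kappa>0$, we attach a \emph{bundle} of weighted arrows of total weight $\kappa$:
\begin{itemize}
\item for type $(0)$, the arrows $x\to x+h$, of weights $\kappa\mu(\{h\})$;
\item for type $(+)$, the two arrows $x\to x\pm h$, each of weight $\kappa/2$;
\item for type $(-)$, the two arrows $x\pm h\to x$, each of weight $\kappa/2$.
\end{itemize}
Arrows of different bundles are regarded as distinct. An arrow $e$ has a tail $e^-\in X$, a head $e^+\in X$ and a weight $w(e)$. The vanishing of the coefficient of $F(v)$ reads
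\begin{equation}\label{balance}
\sigma(v)+\sum_{e^+\in v}w(e)=\tau(v)+\sum_{e^-\in v}w(e)=:m(v).
\end{equation}
Summing over $v$ gives $\sum_v\tau(v)=1$.

\emph{Step 2: a Markov chain on $V$.} Choose $v_0$ with law $\sigma$. From a state $v$, stop with probability $\tau(v)/m(v)$, or follow an arrow $e$ with $e^-\in v$, with probability $w(e)/m(v)$, to the orbit of $e^+$. All stopping probabilities are positive, so the number $n$ of steps is integrable. The expected numbers of visits are the unique solution $\tilde m$ of
$$\tilde m(v)=\sigma(v)+\sum_{e^+\in v}\tilde m(Ge^-)\frac{w(e)}{m(Ge^-)}.$$
By \eqref{balance}, $\tilde m=m$. Hence $v_n$ has law $\tau$, and the expected number of uses of each bundle equals its multiplier.

A complete trajectory $(v_0,e_1,v_1,\dots,e_n,v_n)$ has probability
$$\frac{\sigma(v_0)\,w(e_1)\cdots w(e_n)\,\tau(v_n)}{m(v_0)\cdots m(v_n)}.$$
So the trajectory read backwards is also a Markov chain. It starts with law $\tau$, and from $v$ it either stops or retraces an arrow $e$ with $e^+\in v$, with probability $w(e)/m(v)$.

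\emph{Step 3: lifting to $X$.} Choose a point $\hat v$ in each orbit $v\in V$. For each endpoint $y\in v$ of an arrow, choose $u(y)\in G$ with $y=u(y)\hat v$. Define elements of $G$ by $U_0=\mathrm{Id}$ and
$$W_k=U_{k-1}u(e_k^-)^{-1},\qquad U_k=W_k\,u(e_k^+).$$
Put $x_k=U_k\hat v_k$. Then $x_{k-1}=W_ke_k^-$ and $x_k=W_ke_k^+$.

Let $\F_k$ be generated by $v_0,e_1,\dots,e_k$ and by the bundle of $e_{k+1}$, or the decision to stop. Let $I$, $J_+$ and $J_-$ be the sets of steps of types $(0)$, $(+)$ and $(-)$, and let $J=J_+\cup J_-$. For $k\in J$, let $\varrho_k$ be the number $\|x\|+\|h\|$ attached to the bundle of $e_k$.

In a bundle of type $(0)$ or $(+)$, all arrows have the same tail. For such a step, $W_k$ is therefore $\F_{k-1}$-measurable, and $h_k$ has conditional law $(W_k)_*\mu$, respectively the uniform law on $\{\pm W_kh\}$. By $G$-invariance and Step 2, \eqref{violate} says precisely that the right side of the Farkas combination is positive. This proves (a).

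The same observation shows that the sequence $b_k1_{\{k\in J_+\}}$ is conditionally symmetric. In a bundle of type $(-)$, all arrows have the same head. For such a step,
$$U_n^{-1}W_k=(U_n^{-1}U_k)\,u(e_k^+)^{-1}$$
is determined by $e_{k+1},\dots,e_n$ and by the bundle of $e_k$. Thus the vectors $U_n^{-1}b_k1_{\{k\in J_-\}}$, listed for $k=n,n-1,\dots,1$ and followed by zeros, are conditionally symmetric for the analogous filtration of the backward chain. Apply Lemma \ref{jump} to $\lambda$ times each of the two sequences. Its first conclusion is unaffected by reversing the order of the terms and by applying the isometry $U_n$. Adding the two estimates gives (b).
\end{proof}

\begin{thm}\label{smooth}
Let $\omega$ be an upper modulus of $X$, let $f:X\to\R$ be $L$-Lipschitz and $G$-invariant, and let $\eps>0$. There is a $G$-invariant function $F$ such that, for all $x,h\in X$ and $\mu\in\mathcal P$,
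\begin{itemize}
\item[(i)] $f(x)\le F(x)\le f(x)+L\eps$;
\item[(ii)] $|\Delta_hF(x)|\le\frac14L\eps\,\omega(16\|h\|/\eps)$;
\item[(iii)] $D_\mu F(x)\ge\inf_{\|z\|\le\eps}D_\mu f(x+z)$.
\end{itemize}
In particular, $F$ is $L$-Lipschitz, and it is convex if $f$ is convex.
\end{thm}

\begin{proof}
By rescaling, assume $L=1$ and $\eps=16$. Then (i)--(iii) form a system \eqref{system}, with $\underline f=f$, $\overline f=f+16$, $c(\varrho,t)=4\omega(t)$, and $g$ equal to the right side of (iii). Suppose that it has no invariant solution. Take the path of Lemma \ref{dual}, and take $b_k,a_k$ as in (b) with $R=0$ and $\lambda=1$. Thus $b_k=h_k1_{\{k\in J\}}$.

We shadow the path by one which makes only the steps in $I$, and which is reset when it falls too far away. Put $z_0=0$ and $z_k'=z_{k-1}+b_k$. If $\|z_k'\|\le16$, let $z_k=z_k'$ and $r_k=0$. Otherwise let $z_k=0$ and $r_k=\|z_k'\|$, and call $k$ a \emph{reset}. Let $l$ be a reset, and let $j$ be the preceding reset, or $0$ if there is none. Then $16<r_l\le8+\sum_{j<k\le l}a_k$, so $r_l\le2\sum_{j<k\le l}a_k$. Consequently
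\begin{equation}\label{resets}
\E\sum_kr_k\le4\,\E\sum_{k\in J}\omega(\|h_k\|).
\end{equation}

The path $y_k=x_k-z_k$ is adapted, $y_0=x_0$, and $\|y_k-x_k\|\le16$. For $k\in J$ we have $\|y_k-y_{k-1}\|=r_k$. For $k\in I$ we have $y_k=y_{k-1}+h_k$, so that
$$\E\big[f(y_k)-f(y_{k-1})\mid\F_{k-1}\big]=D_{\mu_k}f(y_{k-1})\ge g(x_{k-1},\mu_k).$$
The increments are bounded and $n$ is integrable, so we may sum over $k$:
$$\E f(x_0)+\E\sum_{k\in I}g(x_{k-1},\mu_k)\le\E f(y_n)+\E\sum_kr_k.$$
Since $f(y_n)\le f(x_n)+16$, this and \eqref{resets} contradict \eqref{violate}.

The last assertion follows from (iii), applied to Dirac measures and to measures with barycenter $0$.
\end{proof}

\begin{rem}
If $T_p(X)<\infty$, then $F'$ is H\"older of order $p-1$, by Lemmas \ref{power} and \ref{diff}. Approximation with this regularity is known from inf-convolution formulas: see Lasry and Lions \cite{LL} for Hilbert spaces and Cepedello Boiso \cite{Cep} for super-reflexive spaces. The new point is \emph{(iii)}. In finite dimension, convolution with a probability measure on $\eps B$ has this property, but its smoothness bounds depend on the dimension.

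Since $f$ and $F$ are Lipschitz, \emph{(iii)} extends to all compactly supported probability measures. For example, on a complex super-reflexive space, every Lipschitz plurisubharmonic function is a uniform limit of plurisubharmonic functions with H\"older continuous derivative.
\end{rem}

\section{Burkholder functions of UMD spaces}

For homogeneous functions, the radius of smoothing should be proportional to $\|x\|$. We call $f$ \emph{$s$-homogeneous} if $f(tx)=t^sf(x)$ for all $t>0$.

\begin{thm}\label{homog}
Suppose that $T=T_p(X)<\infty$, $s>p$ and $0<\eps\le1$. Let $f:X\to\R$ be $s$-homogeneous and $L$-Lipschitz on $B$. There are a constant $A$ and an $s$-homogeneous function $F$ such that, for all $x,h\in X$ and $\mu\in\mathcal P$,
\begin{itemize}
\item[(i)] $f(x)\le F(x)\le f(x)+2^{s-1}L\eps\|x\|^s$;
\item[(ii)] $|\Delta_hF(x)|\le A(\|x\|+\|h\|)^{s-p}\|h\|^p$;
\item[(iii)] $D_\mu F(x)\ge\inf_{\|z\|\le\eps\|x\|}D_\mu f(x+z)$.
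\end{itemize}
\end{thm}

\begin{proof}
The solutions of (i)--(iii) form a convex set which is compact for pointwise convergence. It is preserved by the commuting maps $F\mapsto t^{-s}F(t\,\cdot)$. By the Markov--Kakutani theorem, it suffices to show that this set is not empty for large $A$. If it is empty, take the path of Lemma \ref{dual}, with $G$ trivial.

Put $z_0=0$ and $z_k'=z_{k-1}+h_k1_{\{k\in J\}}$. This time a reset occurs when $\|z_k'\|>\eps\|x_k\|$, and then $z_k=0$ and $r_k=\|z_k'\|$. Otherwise $z_k=z_k'$ and $r_k=0$. Let $y_k=x_k-z_k$ and $y_k'=x_k-z_k'$. Then $y_k'=y_{k-1}+h_k$ for $k\in I$, and $y_k'=y_{k-1}$ for $k\in J$. By homogeneity,
$$|f(x)-f(y)|\le L\max(\|x\|,\|y\|)^{s-1}\|x-y\|.$$
Hence $|f(y_k)-f(y_k')|\le L(2/\eps)^{s-1}r_k^s$ and $f(y_n)\le\overline f(x_n)$, where $\overline f$ is the upper bound in (i). As $\|z_k\|\le\eps\|x_k\|$ for all $k$, the argument of Theorem \ref{smooth} gives
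$$\E f(x_0)+\E\sum_{k\in I}g(x_{k-1},\mu_k)\le\E\overline f(x_n)+L(2/\eps)^{s-1}\E\sum_kr_k^s.$$
This contradicts \eqref{violate} for large $A$, once we show that
\begin{equation}\label{scales}
\E\sum_kr_k^s\le C_{p,s}T^p\,\E\sum_{k\in J}\varrho_k^{s-p}\|h_k\|^p.
\end{equation}

Fix $R\in2^{\mathbb Z}$, and let $\nu_R$ be the number of resets $l$ with $2R<r_l\le4R$. For such an $l$, let $j<l$ be the last index with $\|z_j\|\le R$. There is no reset strictly between $j$ and $l$, so the intervals $(j,l]$ obtained in this way are disjoint.

We claim that $\varrho_k>R$ for every $k\in J\cap(j,l]$. For $j<k<l$ we have $\|x_k\|\ge\|z_k\|>R$. This proves the claim if $l>j+1$, since each step in $(j,l]$ then has an endpoint of norm greater than $R$. If $l=j+1$, then $\|h_l\|\ge r_l-R>R$, and the claim holds again.

With $b_k$ as in Lemma \ref{dual}(b) for this $R$, it follows that
$$\Big\|\sum_{j<k\le l}b_k\Big\|=\|z_l'-z_j\|>R.$$
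Take $\lambda=16/R$ and $\omega(t)=(Tt)^p$. Each of the $\nu_R$ intervals contributes at least $8$ to $\sum_k a_k$, whence
$$8\,\E\nu_R\le2(16T/R)^p\,\E\sum_{k\in J,\ \varrho_k>R}\|h_k\|^p.$$
Multiply by $(4R)^s$ and sum over $R$. Since $s>p$, we have $\sum_{R<\varrho}R^{s-p}\le C_{p,s}\varrho^{s-p}$, and \eqref{scales} follows.
\end{proof}

A \emph{Burkholder function} of exponent $s$ and constant $\beta$ is an $s$-homogeneous function $U:X\times X\to\R$ such that
$$U(x,y)\ge\|y\|^s-\beta^s\|x\|^s,$$
and such that $t\mapsto U(x+th,y+\theta th)$ is concave for all $x,y,h\in X$ and $\theta=\pm1$. Burkholder's theorem states that such a function exists if and only if $C_s(X)\le\beta$; see \cite{Burkholder} and \cite[\S4.5]{HNVW}.

\begin{thm}\label{burk}
Let $1<p\le2$ and $p<s<\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] $X$ is UMD and has type $p$.
\item[(ii)] $X$ has a Fr\'echet differentiable Burkholder function of exponent $s$ whose derivative is H\"older of order $p-1$ on bounded sets.
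\end{itemize}
In this case the constant in \emph{(ii)} can be any $\beta>C_s(X)$.
\end{thm}

\begin{proof}
Assume (i). Let $U_0$ be a Burkholder function with constant $\beta_0=C_s(X)$. By symmetrizing, we may assume that it is even. The function $V(u,v)=U_0(u+v,u-v)$ is concave in each variable and bounded below on bounded sets. Evenness gives $V(u,0)\le V(0,0)=0$, so
$$V(u,v)\le2V(u,0)-V(u,-v)\le-V(u,-v).$$
Thus $V$ is bounded on bounded sets, and by separate concavity it is Lipschitz on bounded sets.

The space $X\oplus_sX$ has martingale type $p$. Apply Theorem \ref{homog} on this space to $f=-U_0$, with $\eps$ so small that $\eta=2^{s-1}L\eps<1$. By Lemma \ref{diff}, the function $U=-F/(1-\eta)$ has the required regularity. Apply property (iii) of that theorem to the uniform measures on $\{\pm(h,\theta h)\}$. It shows that $U$ is midpoint concave, hence concave, in these directions. Property (i) gives
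$$U(x,y)\ge\|y\|^s-\frac{\beta_0^s+\eta}{1-\eta}\|x\|^s,$$
and $\eta$ can be taken arbitrarily small.

Assume (ii). Then $X$ is UMD by Burkholder's theorem. Put $\phi(y)=U(0,y)$, so that $\phi(y)\ge\|y\|^s$ and $\phi(0)=0$. The H\"older condition and homogeneity give $\Delta_h\phi(y)\le M(\|y\|+\|h\|)^{s-p}\|h\|^p$ for some $M$. For $S_k=\sum_{j\le k}\eps_jx_j$ we obtain
\begin{align*}
\|S_n\|_{L_s}^s\le\E\phi(S_n)&\le M\sum_{k\le n}\E(\|S_{k-1}\|+\|x_k\|)^{s-p}\|x_k\|^p\\
&\le M(2\|S_n\|_{L_s})^{s-p}\sum_{k\le n}\|x_k\|^p.
\end{align*}
Hence $X$ has type $p$.
\end{proof}

Every UMD space has type $p$ for all $p$ close enough to $1$. So for every $1<s<\infty$, the constant $C_s(X)$ is the infimum of the constants of the continuously differentiable Burkholder functions of exponent $s$.

\section{Construction of the norm and further discussions}

In this section, $G$ is the group of all surjective linear isometries of $X$.

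\begin{prop}\label{norm}
Let $\omega$ be an upper modulus and $\gamma$ a lower modulus of $X$, and let $0<\eta\le\frac18$. There is a $G$-invariant norm $|\cdot|$ such that
\begin{equation}\label{close}
\|x\|\le|x|\le(1-3\eta)^{-1}\|x\|\qquad(x\in X),
\end{equation}
and whose moduli satisfy
$$\delta(t)\ge\tfrac12\eta\,\gamma(t/4),\qquad\rho(t)\le2\eta\,\omega(160t/\eta).$$
\end{prop}

\begin{proof}
Let $\psi$ be associated with $\gamma$. As it is convex and takes values in $[0,1]$ on $3B$, it is $1$-Lipschitz on $2B$. Hence
$$\tilde\psi(x)=\inf_{y\in2B}\big(\psi(y)+\|x-y\|\big)$$
is a non-negative, convex, $1$-Lipschitz and $G$-invariant function on $X$, equal to $\psi$ on $2B$. Apply Theorem \ref{smooth} to $f=\|\cdot\|+\eta\tilde\psi$, with $L=2$ and $\eps=\eta$. We obtain a convex, $2$-Lipschitz and $G$-invariant function $F$. It satisfies $F(x)\ge\|x\|$ on $X$ and $F(x)\le\|x\|+3\eta$ on $2B$. In particular $F$ is even and $F(0)\le\frac12$.

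Let $|\cdot|$ be the norm whose unit ball is $\{F\le1\}$. It is $G$-invariant and satisfies \eqref{close}. Also $F=1$ on its unit sphere and $F<1$ inside.

\emph{Convexity.} Let $|x|=|y|=1$ and $|x-y|\ge t$. Put $m=\frac{x+y}2$ and $h=\frac{x-y}2$, so that $\|h\|\ge t/4$. If $\|z\|\le\eta$, then $\|x+z\|$ and $\|y+z\|$ lie in $[\frac12,2]$. Theorem \ref{smooth}(iii) therefore gives
$$1-F(m)=\Delta_hF(m)\ge\inf_{\|z\|\le\eta}\Delta_hf(m+z)\ge\eta\,\gamma(t/4).$$
Write $m=|m|m_0$ with $|m_0|=1$. Then
$$1-F(m)=F(m_0)-F(m)\le2\|m_0-m\|\le2(1-|m|).$$
This proves the bound on $\delta$.

\emph{Smoothness.} If $t\ge\frac18$, then $2\eta\,\omega(160t/\eta)\ge320t-2\eta\ge t\ge\rho(t)$. So let $t<\frac18$, $|x|=1$ and $|h|\le t$. Let $x^*$ be a subgradient of $F$ at $x$. Then $\|x^*\|\le2$ and $x^*(x)\ge F(x)-F(0)\ge\frac12$.

Consider $y=x+v$ with $x^*(v)=0$. Both $F(x+v)$ and $F(x-v)$ are at least $1$. Hence $|y|\ge1$, and by Theorem \ref{smooth}(ii),
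$$F(y)-1\le2\Delta_vF(x)\le\eta\,\omega(16\|v\|/\eta).$$
Convexity of $F$ on the segment $[0,y]$, which contains $y/|y|$, gives
$$(|y|-1)(1-F(0))\le F(y)-1.$$
It follows that
\begin{equation}\label{tangent}
|x+v|\le1+2\eta\,\omega(16\|v\|/\eta)\quad\text{whenever }x^*(v)=0.
\end{equation}
Now write $h=\alpha x+v$ with $x^*(v)=0$. Then $|\alpha|\le4t\le\frac12$ and $\|v\|\le5t$. We have
$$x\pm h=(1\pm\alpha)\Big(x\pm\frac v{1\pm\alpha}\Big),\qquad\Big\|\frac v{1\pm\alpha}\Big\|\le10t.$$
By \eqref{tangent}, $\frac12(|x+h|+|x-h|)\le1+2\eta\,\omega(160t/\eta)$.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a Banach space and let $0<\eta\le\frac18$.
\begin{itemize}
\item[(i)] If $X$ has martingale type $p$ and martingale cotype $q$, then there is a $G$-invariant norm satisfying \eqref{close} which is both $p$-uniformly smooth and $q$-uniformly convex. More precisely,
$$\delta(t)\ge\frac\eta2\Big(\frac t{12K_q(X)}\Big)^q,\qquad\rho(t)\le2\eta\Big(\frac{160\,T_p(X)\,t}\eta\Big)^p.$$
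\item[(ii)] Let $\delta_1$ and $\rho_2$ be the moduli of convexity and of smoothness of two equivalent norms on $X$, normalized as in \eqref{equiv}. Then there is a $G$-invariant norm satisfying \eqref{close} for which
$$\delta(t)\ge\frac\eta{72a^2}\,\delta_1\Big(\frac t{8a}\Big),\qquad\rho(t)\le4\eta\,\rho_2\Big(\frac{320\,a\,t}\eta\Big).$$
\end{itemize}
\end{thm}

\begin{proof}
Combine Proposition \ref{norm} with Lemma \ref{power} for (i), and with Lemma \ref{general} for (ii).
\end{proof}

\begin{rem}
For fixed $p$, $q$ and $\eta$, the dependence on $T_p(X)$ and on $K_q(X)$ in \emph{(i)} is optimal up to constant factors. This is so even when only one of the two moduli is prescribed, since the martingale inequalities can be recovered from the moduli \cite{Pisier75}.

Because of the $G$-invariance, a complex norm is replaced by a complex norm, and a $1$-unconditional or $1$-symmetric basis remains so. Invariant norms which are uniformly convex and uniformly smooth, without optimal moduli, were obtained in \cite{BFGM}.
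\end{rem}

\begin{cor}
A UMD space has an equivalent norm which is both $p$-uniformly smooth and $q$-uniformly convex if and only if it has type $p$ and cotype $q$. Such norms are then dense among all equivalent norms.
\end{cor}

\begin{proof}
In a UMD space, type $p$ and cotype $q$ are equivalent to martingale type $p$ and martingale cotype $q$. These are necessary by Pisier's theorem. For sufficiency and density, apply Theorem \ref{main}(i) to an arbitrary equivalent norm.
\end{proof}

The extreme exponents of a space need not be attained. Even so, one norm realizes all the available exponents.

\begin{cor}
Every super-reflexive space $X$ has an equivalent norm which is $p$-uniformly smooth for every $p$ with $T_p(X)<\infty$, and $q$-uniformly convex for every $q$ with $K_q(X)<\infty$.
\end{cor}

\begin{proof}
Choose exponents $q_n$ with $K_{q_n}(X)<\infty$, such that every $q$ with $K_q(X)<\infty$ is at least some $q_n$. Averaging the functions $\psi$ of Lemma \ref{power} shows that $\sum_{n\ge1}2^{-n}(t/3K_{q_n}(X))^{q_n}$ is a lower modulus. Apply Proposition \ref{norm} with the trivial upper modulus $\omega(t)=t$. We get a norm which is $q$-uniformly convex for all these $q$.

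Do the same on $X^*$. By reflexivity and the duality between the two moduli \cite[\S1.e]{LT}, we get a norm on $X$ which is $p$-uniformly smooth for all $p$ with $T_p(X)<\infty$. Now apply Theorem \ref{main}(ii) to these two norms.
\end{proof}

The exponents of the two moduli do not detect the UMD property. Indeed, for $1<p<2<q<\infty$, Qiu's lattice $X(p,q)$ is $p$-convex and $q$-concave but is not UMD \cite{Qiu}, and $p,q$ may be as close to $2$ as we wish. In Theorem \ref{burk} the two properties are carried separately: the concavity of $U$ gives the UMD property, and its smoothness gives the type. Our argument loses an arbitrarily small amount in the constant, and we do not know whether this loss is needed.

\begin{prob}
Does every UMD space have a Fr\'echet differentiable Burkholder function of exponent $s$ whose constant is exactly $C_s(X)$?
\end{prob}

\begin{thebibliography}{99}

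\bibitem{Asplund}
E.~Asplund. Averaged norms. {\em Israel J. Math.}, 5:227--233, 1967.

\bibitem{BFGM}
U.~Bader, A.~Furman, T.~Gelander and N.~Monod. Property (T) and rigidity for actions on Banach spaces. {\em Acta Math.}, 198:57--105, 2007.

\bibitem{Bourgain}
J.~Bourgain. Some remarks on Banach spaces in which martingale difference sequences are unconditional. {\em Ark. Mat.}, 21:163--168, 1983.

\bibitem{Burkholder}
D.~L. Burkholder. Martingales and singular integrals in Banach spaces. In {\em Handbook of the geometry of Banach spaces, Vol. I}, pages 233--269. North-Holland, 2001.

\bibitem{Cep}
M.~Cepedello Boiso. On regularization in superreflexive Banach spaces by infimal convolution formulas. {\em Studia Math.}, 129:265--284, 1998.

\bibitem{DGZ}
R.~Deville, G.~Godefroy and V.~Zizler. {\em Smoothness and renormings in Banach spaces}. Longman, 1993.

\bibitem{Enflo}
P.~Enflo. Banach spaces which can be given an equivalent uniformly convex norm. {\em Israel J. Math.}, 13:281--288, 1972.

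\bibitem{Figiel}
T.~Figiel. On the moduli of convexity and smoothness. {\em Studia Math.}, 56:121--155, 1976.

\bibitem{HNVW}
T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis. {\em Analysis in Banach spaces, Vol. I}. Springer, 2016.

\bibitem{LL}
J.-M. Lasry and P.-L. Lions. A remark on regularization in Hilbert spaces. {\em Israel J. Math.}, 55:257--266, 1986.

\bibitem{LT}
J.~Lindenstrauss and L.~Tzafriri. {\em Classical Banach spaces II}. Springer, 1979.

\bibitem{LZ}
T.~J. Lyons and W.~A. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. {\em Ast\'erisque}, 157--158:249--271, 1988.

\bibitem{NPSS}
A.~Naor, Y.~Peres, O.~Schramm and S.~Sheffield. Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces. {\em Duke Math. J.}, 134:165--197, 2006.

\bibitem{Neerven}
J.~van Neerven. UMD spaces, UMD$^+$ spaces, and Bourgain's vector-valued Stein inequality. arXiv:2612.17125, 2026.

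\bibitem{Pisier75}
G.~Pisier. Martingales with values in uniformly convex spaces. {\em Israel J. Math.}, 20: 326--350, 1975.

\bibitem{PisierBook}
G.~Pisier. {\em Martingales in Banach spaces}. Cambridge University Press, 2016.

\bibitem{PX}
G.~Pisier and Q.~Xu. The strong $p$-variation of martingales and orthogonal series. {\em Probab. Theory Related Fields}, 77:497--514, 1988.

\bibitem{Qiu}
Y.~Qiu. On the UMD constants for a class of iterated $L_p(L_q)$ spaces. {\em J. Funct. Anal.}, 263:2409--2429, 2012. arXiv:1112.0739.

\end{thebibliography}
\end{document}
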